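\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Area-minimizing hypersurfaces with a prescribed closed singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular set of an area-minimizing hypersurface in an $n$-dimensional Riemannian manifold has dimension at most $n-8$. We prove that for every $n\ge9$ and every closed set $K\subset\R^{n-8}$, there is a $C^\infty$ metric on $\R^n$, arbitrarily close to the Euclidean one, that admits an area-minimizing hypersurface with singular set $\{0\}\times K$. If $K$ is compact, it is also the singular set of the unique minimizer in any nonzero codimension one homology class of any closed oriented $n$-manifold, for a suitable $C^\infty$ metric. This answers Almgren's question on fractal singular sets in codimension one, for smooth metrics.
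\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected oriented $n$-manifold with a $C^\infty$ Riemannian metric $g$. By an \emph{area-minimizing hypersurface} we mean a locally integral $(n-1)$-current $T$ without boundary whose mass cannot be lowered by adding the boundary of a compactly supported integral $n$-current. If $M$ is closed, every class $\alpha\in H_{n-1}(M;\mathbb Z)$ contains such a current, which we call a \emph{minimizer in $\alpha$}. A point of the support of $T$ is \emph{regular} if the support is a smooth embedded hypersurface near it. The remaining points of the support form the \emph{singular set}.

The singular set is closed. It is empty if $n\le7$, and in general it has Hausdorff dimension at most $n-8$ \cite{Fe} and is $(n-8)$-rectifiable \cite{S95,NV}. The basic singular example is the Simons cone $\{|x|=|z|\}\subset\R^4\times\R^4$ \cite{BDG}. These results leave the following open.

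\medskip
\noindent\textbf{Question.} \emph{Which closed subsets of $\R^{n-8}$ occur as singular sets of area-minimizing hypersurfaces in smooth $n$-manifolds? Does a Cantor set of fractional dimension occur?}
\medskip

The second half is the codimension one case of a question of Almgren \cite[Problem 5.4]{Br}. Theorem \ref{thm:main}, proved in Section 3, shows that all closed subsets occur. We write $g_0$ for the Euclidean metric.

\begin{thm}\label{thm:main}
Let $\ell\ge1$ and $n=8+\ell$, and let $K\subset\R^\ell$ be a nonempty closed set.
\begin{enumerate}
\item There are a function $\omega\in C^\infty(\R^n)$ and an open set $E\subset\R^n$ such that $\partial E$ is an area-minimizing hypersurface for the metric $e^{2\omega/(n-1)}g_0$, and its singular set is exactly $\{0\}\times K$. For any given $k$, the norm $\|\omega\|_{C^k(\R^n)}$ can be made arbitrarily small.
\item Suppose that $K$ is compact. Let $M$ be a closed connected oriented $n$-manifold, identify $\R^n$ with a coordinate patch in $M$, and let $\alpha\in H_{n-1}(M;\mathbb Z)$ be nonzero. Then there is a $C^\infty$ metric on $M$ for which $\alpha$ contains exactly one minimizer, and the singular set of this minimizer is $\{0\}\times K$.
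\end{enumerate}
\end{thm}

Part (2) and its proof have the following consequences.

\begin{cor}\label{cor}
Let $M$ and $\alpha$ be as in Theorem \ref{thm:main}(2).
\begin{enumerate}
\item Every real number in $[0,n-8]$ is the Hausdorff dimension of the singular set of the minimizer in $\alpha$ for some $C^\infty$ metric. The singular set can also be a Cantor set of positive $(n-8)$-dimensional measure.
\item If $n=9$ and $\alpha$ is primitive, there are metrics $g_i$, converging in $C^\infty$ to a Riemannian metric, and $g_i$-minimizers in $\alpha$ without singular points whose fourth Betti numbers tend to infinity.
\end{enumerate}
\end{cor}

The closest earlier result is due to L. Simon \cite{S23}. For every closed $K$ he constructed a \emph{strictly stable} minimal hypersurface with singular set $\{0\}\times K$, in a smooth metric close to $g_0$. Stability concerns only the second variation, and his theorem does not assert that the examples minimize area. Z. Liu \cite{Liu} answered Almgren's question for smooth metrics in higher codimension. His singularities are crossings of smooth sheets, which minimizing hypersurfaces cannot have. In codimension one, N. Smale \cite{Sm1,Sm2} constructed homological minimizers that are singular at points or along smooth submanifolds (see also Y. Zhang \cite{Zh}), and G. Sz\'ekelyhidi \cite{Sz} constructed isolated singularities with cylindrical tangent cones. We know of no earlier area-minimizing hypersurface with a fractal singular set. Corollary \ref{cor}(2) shows that N. Edelen's theorem on finiteness of diffeomorphism types in $8$-manifolds, which allows the metric to vary \cite{Ed}, does not extend in that form to dimension nine. Our metrics are not real analytic, and we say nothing about the Question for analytic metrics or for $g_0$ itself.

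Our method is loosely inspired by the merging lemma of M. Gerber and W.-K. Ku \cite[Lemma 2.2]{GK}, which has a forerunner in \cite{GS}. They interpolate between two nearby foliations by geodesics, and only afterwards write down a metric for which the interpolated curves are geodesics. Because a whole foliation is carried along, they also control the neighbors of the central geodesic. Here we interpolate between a foliation around the Simons cone, used over $K$, and foliations around smooth minimal hypersurfaces close to the cone, used over the complement of $K$. We then write down a metric for which the central leaf is minimal and the mean curvature vectors of all other leaves point toward it. This forces the central leaf to minimize area.

We borrow three ideas directly. The use of hypersurfaces $|x|=u(z,y)$ that smooth the cone at a scale vanishing to infinite order on $K$ is Simon's \cite{S23}. The passage from a foliation to the minimizing property is the subcalibration argument of G. De Philippis and E. Paolini \cite{DP}, who applied it to the level sets of $|x|^4-|z|^4$. Enlarging the metric away from a local minimizer, as we do for part (2), is a device from \cite{Sm1,Zh}.

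Section 2 contains the lemmas on which the construction rests. Standard facts about currents and sets of finite perimeter, including the compactness theorem, the monotonicity formula and Allard's theorem, can be found in \cite{S83}.

\section{Some preliminary lemmas}

Points of $\R^n=\R^4\times\R^4\times\R^\ell$ are written $(x,z,y)$. For a positive function $u$ of $(z,y)$, or of $z$ alone, let
\[
\M(u)=(1+|\nabla u|^2)(u\Delta u-3)-u\,\nabla^2u(\nabla u,\nabla u).
\]
The hypersurface $\{|x|=u\}$ is minimal for $g_0$ exactly when $\M(u)=0$. The solution $u=|z|$ gives the Simons cone. The equation is invariant under the rescaling $u\mapsto a\,u(\cdot/a)$.

The smooth solution in our first lemma is classical \cite{BDG,HS}. We include a proof because we need the explicit inequality in (1). A radial function on $\R^4$ is also regarded as a function of $s=|z|$, and a prime denotes $d/ds$.

\begin{lem}\label{lem:leaf}
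There is a radial function $U\in C^\infty(\R^4)$ with $\M(U)=0$ and $U(0)=1$ that has the following properties.
\begin{enumerate}
\item $0\le U'<1$, $\max(1,s)\le U\le1+s$, and $0<UU''\le\frac34(1-U'^4)$.
\item The function $\psi=U-sU'$ is positive, and $-2\le s\psi'/\psi\le0$.
\item $|\partial^\gamma(U-|z|)|\le C_\gamma|z|^{-|\gamma|}$ for $|z|\ge1$ and every multi-index $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $a$, the substitution $U(z)=1+a^2V(z/a)$ turns $\M(U)=0$ into a small perturbation of $\Delta V=3$ on the unit ball. The implicit function theorem, applied to radial $C^{2,1/2}$ functions with zero boundary values, gives a solution, which is smooth by elliptic regularity. After rescaling, $U(0)=1$, and then $U''(0)=3/4$. We continue $U$ as a solution of the radial equation
\begin{equation}\label{eq:radial}
UU''+3(1+U'^2)(UU'/s-1)=0.
\end{equation}

Put $P=U'^2$, $Q=1-P$, $k=UU'/s$, $j=1-k$ and $w=j/Q$. Then $w(0)=1/4$ and $UU''=3(1+P)j$. Differentiating, we get
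\begin{equation}\label{eq:system}
sj'=Q-(4+3P)j,\qquad sQ'=-6P(1+P)j/k,
\end{equation}
and hence
\[
sw'=1-(4+3P)w+6P(1+P)w^2/k.
\]
Consider the maximal interval $(0,s_*)$ on which $U$ exists, $0<U'<1$ and $0<w<1/3$. There $(1+P)/k=(2-Q)/(1-wQ)\le2$, so
\[
1-7w\le sw'\le(1-4w)(1-3Pw).
\]
It follows that $1/7\le w\le1/4$. Consequently $U''>0$ and $sQ'\ge-3Q$. None of the conditions defining $s_*$ can therefore fail at a finite value, and $s_*=\infty$. The bound $j\le Q/4$ gives the last inequality in (1). It also gives $k\ge(3+U'^2)/4\ge U'$, that is, $U\ge s$. The rest of (1) is clear.

For (2), we compute
\[
\psi=\frac{UQ(1-w)}{k}>0,\qquad
\frac{s\psi'}{\psi}=-\frac{s^2U''}{\psi}=-3P\,\frac{1+P}{k}\,\frac{w}{1-w}\in[-2,0].
\]
In particular $\psi\le1$, so $Q\le4/(3s)$.

The system (\ref{eq:system}) for $(Q,j)$ is autonomous in $\log s$. Its right side is smooth on $[0,1]\times[0,1/4]$ and vanishes at the origin. Hence $(s\,d/ds)^iQ=O(1/s)$ for every $i$. For $s\ge1$ the same bounds hold for $1-U'=1-\sqrt{1-Q}$. Together with $0\le U-s\le1$, this gives (3).
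\end{proof}

Let $L$ be the linearization of $\M$ at $U$, acting on functions on $\R^4$, and let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The next lemma inverts $L$ on radial functions.

\begin{lem}\label{lem:inverse}
For every radial $f\in C^\infty(\R^4)$ there is a unique radial $v=Gf\in C^\infty(\R^4)$ with $Lv=f$ and $v(0)=0$. It satisfies
\begin{equation}\label{eq:G0}
|v(s)|\le s\int_0^s\frac{|f(r)|}{U(r)}\,dr.
\end{equation}
Moreover, with suprema taken over the ball of radius $\langle\xi\rangle/2$ about $\xi$,
\begin{equation}\label{eq:G1}
\langle\xi\rangle^{|\gamma|}|\partial^\gamma v(\xi)|\le C_\gamma\Big(\sup|v|+\sum_{|\gamma'|\le|\gamma|}\langle\xi\rangle^{1+|\gamma'|}\sup|\partial^{\gamma'}f|\Big).
\end{equation}
\end{lem}

\begin{proof}
The leading coefficients of $L$ are $U((1+|\nabla U|^2)\delta_{ij}-U_iU_j)$, so $L$ is elliptic. The Dirichlet problem for $Lv=f$ on a small ball about $0$, with zero boundary values, has a unique solution. This solution is smooth and radial, and it extends to $\R^4$ as a solution of a linear ordinary differential equation. Scale invariance gives $L\psi=0$, so we can subtract a multiple of $\psi$ to get $v(0)=0$.

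By (\ref{eq:radial}), on radial functions $Lv=U(v''+A_1v'+A_0v)$, where, in the notation of the preceding proof,
\[
sA_1=3(1+P)-6Pj/k\ge3.
\]
The function $\phi=\psi\,(v/\psi)'$ vanishes at $0$ and satisfies
\[
\phi'+(A_1+\psi'/\psi)\phi=f/U.
\]
The coefficient of $\phi$ is positive by Lemma \ref{lem:leaf}(2), so $|\phi(s)|\le\int_0^s|f|/U$. Since $\psi$ decreases and $v(s)=\psi(s)\int_0^s\phi/\psi$, we obtain (\ref{eq:G0}), and with it uniqueness.

Finally, rescale the ball in (\ref{eq:G1}) to unit size. By Lemma \ref{lem:leaf}, the operator $\langle\xi\rangle L$ becomes uniformly elliptic, and all derivatives of its coefficients are bounded independently of $\xi$. Thus (\ref{eq:G1}) follows from the interior elliptic estimates.
\end{proof}

We now describe the foliations that will certify the minimizing property. For a function $F$ without critical points on a Riemannian $n$-manifold, let $H_F=\dv(\nabla F/|\nabla F|)$ be the mean curvature of its level sets. If the metric is multiplied by $e^{2\omega/(n-1)}$, then $H_F$ is replaced by
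\begin{equation}\label{eq:conformal}
e^{-\omega/(n-1)}\big(H_F+X\cdot\nabla\omega\big),\qquad X=\nabla F/|\nabla F|.
\end{equation}

\begin{defn}
A continuous function $F$ on an oriented Riemannian $n$-manifold $N$ is a \emph{barrier} if $\{F=0\}$ has locally finite $\Hm^{n-1}$ measure and there is a closed set $B\subset N$ with $\Hm^{n-1}(B)=0$ such that, on $N\setminus B$, the function $F$ is smooth, has no critical points, and has the same sign as $H_F$.
\end{defn}

For a barrier, the set $E=\{F<0\}$ has locally finite perimeter, and its perimeter measure is the restriction of $\Hm^{n-1}$ to $\{F=0\}$. The following is the argument of \cite{DP}, in the form that we need.

\begin{lem}\label{lem:barrier}
Suppose that $N$ has no compact component and that $F$ is a barrier on $N$. Let $T=\partial[\![E]\!]$, where $E=\{F<0\}$, and let $\mu$ be a positive integer. Let $f\ne0$ be an integer-valued $BV$ function with compact support in an open set $A\Subset N$. Then $\mu T+\partial(f[\![N]\!])$ has strictly larger mass in $A$ than $\mu T$.
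\end{lem}

\begin{proof}
First let $E'$ be a set of locally finite perimeter that differs from $E$ only in a compact subset of $A$, and let $X=\nabla F/|\nabla F|$. Since $\Hm^{n-1}(B)=0$, there are smooth functions $0\le\zeta_i\le1$ that vanish near $B\cap\overline A$, tend to $1$ pointwise off $B$, and satisfy $\int|\nabla\zeta_i|\to0$. Off $B$, the field $X$ has unit length and is the outer normal along $\partial E$. The divergence theorem gives
\[
\int(1_{E'}-1_E)\dv(\zeta_iX)\le\operatorname{Per}(E';A)-\int_{\partial E\cap A}\zeta_i\,d\Hm^{n-1}.
\]
The sign condition says that $(1_{E'}-1_E)\dv X=|H_F|$ almost everywhere on $E\triangle E'$. By Fatou's lemma,
\[
\operatorname{Per}(E';A)\ge\operatorname{Per}(E;A)+\int_{E\triangle E'}|H_F|.
\]
The last integral is positive unless $E'=E$ almost everywhere.

By the coarea formula, the mass of $\mu T+\partial(f[\![N]\!])$ in $A$ is $\sum_{i\in\mathbb Z}\operatorname{Per}(E_i;A)$, where $E_i=\{\mu1_E+f\ge i\}$. The inequality above applies to $E_1,\dots,E_\mu$, so the sum is at least $\mu\operatorname{Per}(E;A)$. Suppose that equality holds. Then $E_1=\dots=E_\mu=E$, and the relatively compact sets $E_{\mu+1}$ and $N\setminus E_0$ have zero perimeter. They are therefore null sets, and $f=0$.
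\end{proof}

The last lemma is our counterpart of \cite[Lemma 2.2]{GK}. It attaches a foliation to an approximate solution $u$ of $\M(u)=0$, and supplies a metric for which the foliation has the required mean curvature. The metric is Euclidean wherever $u$ is an exact solution. Fix $\kappa\in C_c^\infty((\frac12,2))$ with $\kappa(1)=0$ and $\kappa'(1)=1$. For a positive function $u(z,y)$, put
\[
P=|\nabla u|^2,\qquad Z=\frac{u\,\nabla^2u(\nabla u,\nabla u)}{1+P},\qquad q=\frac{\M(u)}{(1+P)^2},
\]
and define
\[
F_u=|x|^{7/2}-u^{7/2},\qquad\omega_u=q\,\kappa(|x|/u).
\]

\begin{lem}\label{lem:merge}
There is a constant $\eta>0$ with the following property. Let $u$ be a smooth positive function on an open set $O\subset\R^4\times\R^\ell$, and assume that
\begin{enumerate}
\item[(i)] $P\le1+\eta$ and $Z\le P\big(\frac34(1-P)+\eta\big)$;
\item[(ii)] $|q|+u|\nabla q|\le\eta$.
\end{enumerate}
Then, for the metric $e^{2\omega_u/(n-1)}g_0$, we have $H_{F_u}=hF_u$ on $(\R^4\setminus\{0\})\times O$, where $h$ is smooth and positive.
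\end{lem}

\begin{proof}
Let $\tau=|x|/u$, $\lambda=\tau^{5/2}$ and $W=(\lambda^2+P)^{1/2}$. The Euclidean unit normal to the level sets of $F_u$ is $X=W^{-1}(\lambda x/|x|,-\nabla u)$. Differentiation gives
\[
uW^3\dv X=\tau^{3/2}\big(3\lambda^2+\tfrac{11}2P\big)-W^2u\Delta u+(1+P)Z-\tfrac52\lambda^2P.
\]
Substituting $u\Delta u=3+Z+(1+P)q$, we obtain
\begin{equation}\label{eq:div}
uW^3\dv X=(\tau^{3/2}-1)\,\Gamma-W^2(1+P)q,
\end{equation}
where
\[
\Gamma=3\lambda^2+\tfrac{11}2P-\big(\tfrac52P+Z\big)\frac{\tau^5-1}{\tau^{3/2}-1}.
\]

We show that $\Gamma\ge cW^2$ for an absolute constant $c>0$ and all small $\eta$. Write $r=\tau^{1/2}$, so that $\lambda=r^5$. The inequality $|\sinh(5\theta/2)|\ge\frac52|\sinh\theta|$ gives $r^2+r^{-2}-2\le\frac4{25}(\lambda+\lambda^{-1}-2)$. Therefore
\[
0<\frac{\tau^5-1}{\tau^{3/2}-1}=1+\lambda\Big(r^2+r^{-2}+\frac1{r+1+r^{-1}}\Big)
\le\tfrac4{25}\lambda^2+\tfrac{151}{75}\lambda+\tfrac{29}{25}.
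\]
By (i), $\frac52P+Z\le mP$, where $m=\frac14(13-3P)+\eta>0$. Hence
\[
\Gamma\ge a_1\lambda^2-a_2\lambda\sqrt P+a_3P,
\]
with
\[
a_1=3-\tfrac4{25}mP,\qquad a_2=\tfrac{151}{75}m\sqrt P,\qquad a_3=\tfrac{11}2-\tfrac{29}{25}m.
\]
Suppose for the moment that $\eta=0$ and $0\le P\le1$. Then $mP\le5/2$, so $a_1\ge2.6$, and $a_3=1.73+0.87P$. Also $m^2P\le(15+10P)/4$, because
\[
4(15+10P)-P(13-3P)^2=3(1-P)^2(20-3P).
\]
It follows that
\[
a_2^2\le15.3+10.2P<17.9+9P\le4a_1a_3.
\]
So the quadratic form with coefficients $a_1,-a_2,a_3$ is positive definite. By compactness, it is uniformly positive definite for small $\eta$ and $0\le P\le1+\eta$. Evaluating it at $(\lambda,\sqrt P)$ gives $\Gamma\ge cW^2$.

From (\ref{eq:div}) and the definition of $\omega_u$,
\[
uW(\dv X+X\cdot\nabla\omega_u)=(\tau^{3/2}-1)\,\Gamma/W^2+\mathcal R,
\]
where
\[
\mathcal R=q\big[\kappa'(\tau)(\lambda+\tau P)-(1+P)\big]-\kappa(\tau)\,u\,\nabla u\cdot\nabla q.
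\]
Both $\kappa(\tau)$ and the expression in square brackets vanish at $\tau=1$, and both are independent of $\tau$ outside $[\frac12,2]$. Thus $\mathcal R/(\tau^{3/2}-1)$ is smooth, and by (ii) it is bounded by $C\eta$ for an absolute constant $C$. We take $\eta<c/C$. Since $F_u$ is a smooth positive multiple of $\tau^{3/2}-1$, the lemma follows from (\ref{eq:conformal}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We will apply Lemma \ref{lem:merge} to a function that equals $|z|$ over $K$ and is close to a rescaled copy of $U$ over each point of $\Omega=\R^\ell\setminus K$. The metric is smooth only if $\M(u)$ vanishes to infinite order as the scale shrinks, so we first introduce notation for orders of vanishing.

Let $d$ be a regularized distance to $K$ \cite[Chapter VI, \S2]{St}. This is a smooth function on $\Omega$, comparable to the distance to $K$, with $|\partial^\beta d|\le C_\beta d^{1-|\beta|}$. For a parameter $\epsilon\in(0,1]$, put
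\[
\rho(y)=\epsilon e^{-1/d(y)},\qquad\sigma=(\rho^2+|z|^2)^{1/2},\qquad u_0(z,y)=\rho\,U(z/\rho).
\]
Every derivative of $\log\rho$ of positive order is bounded by a power of $1/d$. It is therefore $O(\rho^{-\delta})$ for every $\delta>0$, uniformly in $\epsilon$.

Let $\A(a,b)$ be the space of smooth functions $f$ on $\R^4\times\Omega$, depending on $\epsilon$, such that for all multi-indices $\gamma,\beta$ and all $\delta,R>0$,
\[
|\partial_z^\gamma\partial_y^\beta f|\le C\rho^{a-\delta}\sigma^{b-|\gamma|}\quad\text{for }|z|\le R,
\]
with $C$ independent of $z$, $y$ and $\epsilon$. Indices add under multiplication. The operator $\partial_z$ lowers $b$ by one, and $\partial_y$ preserves the space. Also
\[
\A(a+1,b)\subset\A(a,b+1)\subset\A(a,b).
\]
In terms of $\tilde f(\xi,y)=f(\rho\xi,y)$, membership in $\A(a,b)$ is equivalent to the estimates
\begin{equation}\label{eq:rescaled}
|\partial_\xi^\gamma\partial_y^\beta\tilde f|\le C\rho^{a+b-\delta}\langle\xi\rangle^{b-|\gamma|}\quad\text{for }|\xi|\le R/\rho,
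\end{equation}
because differentiation in $y$ at fixed $\xi$ is the operator $\partial_y+(\partial_y\log\rho)\,z\cdot\partial_z$. By Lemma \ref{lem:leaf},
\[
\sigma/\sqrt2\le u_0\le\sqrt2\,\sigma,\qquad u_0\in\A(0,1),\qquad
\partial_yu_0=(\partial_y\rho)\,\psi(z/\rho)\in\A(1,0).
\]

Write $J(u)=(\nabla u,u\nabla^2u)$. Let $J_0$ be obtained from $J(u_0)$ by replacing every entry that involves a $y$-derivative by zero. The rules above give
\begin{equation}\label{eq:jet}
J_0\in\A(0,0),\qquad J(u)-J_0\in\A(1,0)\quad\text{whenever }u-u_0\in\A(1,1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We deduce the two parts of the theorem from two claims, which are proved afterwards.

\begin{claim}\label{claim:formal}
There is a function $u$ on $\R^4\times\Omega$, radial in $z$, such that $u-u_0\in\A(1,1)$, $u=|z|$ for $|z|\ge2$, and $\M(u)\in\A(1,b)$ for every $b$.
\end{claim}

Take this $u$, with $\epsilon$ small. Then $\sigma/2\le u\le2\sigma$ and
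\begin{equation}\label{eq:close}
\big|u-|z|\big|\le C\rho^{1/2}.
\end{equation}
On each set $\{|z|\ge r\}$ with $r>0$, all derivatives of $u-|z|$ are $O(\rho^{1/2})$ as well, by Lemma \ref{lem:leaf}(3). We set $u=|z|$ for $y\in K$. Since $\rho$ decays faster than any power of $d$, the extended function is continuous, and it is smooth and positive on the set $O=(\R^4\times\R^\ell)\setminus(\{0\}\times K)$. At points of $O$ over $K$ it agrees with $|z|$ to infinite order.

We check the hypotheses of Lemma \ref{lem:merge}. If $y\in K$ or $|z|\ge2$, then $P=1$, $Z=0$, and $q$ vanishes to infinite order. Elsewhere $|J(u)-J_0|\le C\epsilon^{1/2}$ by (\ref{eq:jet}). Evaluating $U$ and its derivatives at $z/\rho$, we get $P=U'^2+O(\epsilon^{1/2})$. Since $\nabla_zu$ is parallel to $z$, Lemma \ref{lem:leaf}(1) gives
\[
(1+P)Z\le(UU''+C\epsilon^{1/2})P\le\big(\tfrac34(1-P^2)+C'\epsilon^{1/2}\big)P.
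\]
So (i) holds for small $\epsilon$. Because $(1+P)^{-2}\in\A(0,0)$, we have $q\in\A(1,b)$ for every $b$. This gives (ii).

On the support of $\omega_u$ we have $|z|\le2$, and $|x|$, $u$ and $\sigma$ are comparable. There the derivatives of $\kappa(|x|/u)$ of order $k$ are $O(\rho^{-\delta}\sigma^{-k})$. As $q\in\A(1,b)$ for every $b$, it follows that
\[
|\nabla^k\omega_u|\le C_k\rho^{1/2}\le C_k\epsilon^{1/2}\quad\text{on }\R^8\times\Omega,\text{ for every }k\ge0.
\]
Thus $\omega_u$, extended by zero, is smooth on $\R^n$ and vanishes to infinite order over $K$.

For the sake of Corollary \ref{cor}, we allow the cone to be smoothed to either side. Write $\Omega$ as a disjoint union of open sets $\Omega_+$ and $\Omega_-$, with $\Omega_-$ bounded. (For the theorem itself, $\Omega_-=\emptyset$ will do.) Let $\iota(x,z,y)=(z,x,y)$, and define
\[
(F,\omega)=\begin{cases}(F_u,\omega_u),&\text{if }y\notin\Omega_-;\\
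(-F_u\circ\iota,\ \omega_u\circ\iota),&\text{if }y\in\Omega_-.\end{cases}
\]
At points over $K$ with $x\ne0$ and $z\ne0$, both pairs agree to infinite order with $(|x|^{7/2}-|z|^{7/2},0)$. Hence $\omega$ is smooth, $F$ is continuous, and $F$ is smooth without critical points on the open set
\[
\{x\ne0,\ z\ne0\}\cup\{x\ne0,\ y\in\Omega_+\}\cup\{z\ne0,\ y\in\Omega_-\}.
\]
On this set Lemma \ref{lem:merge} gives $H_F=hF$ with $h>0$, for the metric $e^{2\omega/(n-1)}g_0$. The complement of the set lies in two subspaces of codimension four. The zero set $\Sigma=\{F=0\}$ has locally finite area, since $\nabla u$ is bounded. So $F$ is a barrier.

Every compactly supported integral $(n-1)$-cycle in $\R^n$ has the form $\partial(f[\![\R^n]\!])$, with $f$ an integer-valued $BV$ function of compact support. By Lemma \ref{lem:barrier}, the boundary $\Sigma$ of $E=\{F<0\}$ is area-minimizing. It is smooth outside $K'=\{(0,0)\}\times K$. By (\ref{eq:close}), its tangent cone at each point of $K'$ is the product of the Simons cone with $\R^\ell$, so all these points are singular. Thus part (1) follows from Claim \ref{claim:formal}.

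For part (2), write $\alpha=\mu\alpha_0$ with $\alpha_0$ primitive and $\mu\ge1$.

\begin{claim}\label{claim:closed}
There is a compact oriented hypersurface $\Sigma_M\subset M$ representing $\alpha_0$, equal to $\Sigma$ near $K'$ and smooth elsewhere, such that $(a)$ $M\setminus\Sigma_M$ is connected, and $(b)$ for some smooth metric $\hat g$ on $M$, $\Sigma_M$ is the zero set of a barrier, positive on its positive side, on an open neighborhood $N$ of $\Sigma_M$.
\end{claim}

By $(a)$, $N\ne M$, and there is a compact connected set $Y\subset M\setminus\Sigma_M$ that contains $M\setminus N$. Choose $r>0$ and a smooth function $\vartheta\ge0$ that equals $1$ on the $r$-neighborhood of $Y$ and vanishes near $\Sigma_M$. Let $g=(1+t\vartheta)^2\hat g$, where $t>0$, and let $T$ be any $g$-minimizer in $\alpha$. Its mass is at most that of $\mu[\![\Sigma_M]\!]$, which does not depend on $t$.

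Suppose that the support of $T$ contains a point of $Y$. On the $\hat g$-ball of radius $r$ about this point, $g$ is a constant multiple of $\hat g$, so $T$ is stationary for $\hat g$ there. The monotonicity formula bounds the $g$-mass of $T$ from below by $c(1+t)^{n-1}$, with $c>0$ independent of $t$ and $T$. We fix $t$ so large that this is impossible.

Now $T-\mu[\![\Sigma_M]\!]=\partial(f[\![M]\!])$ for an integer-valued $BV$ function $f$, which must be constant near $Y$. After subtracting this constant, $f$ has compact support in $N$. We have $g\ge\hat g$, with equality near $\Sigma_M$. By Lemma \ref{lem:barrier}, $T$ can be a minimizer only if $f=0$. Thus part (2) follows from Claim \ref{claim:closed}.

\medskip
We now prove Claim \ref{claim:formal}. There is a polynomial $\Pi$ such that $\M(u)=\Pi(J(u))$, and $\Pi(J_0)=0$ because $\M(U)=0$. By (\ref{eq:jet}), $\M(u_0)\in\A(1,0)$.

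Suppose that $u-u_0\in\A(1,1)$ and $v\in\A(1,b+1)$, where $b\ge0$. Then
\[
J(u+v)-J(u)=(\nabla v,\ v\nabla^2u+u\nabla^2v+v\nabla^2v)\in\A(1,b).
\]
Modulo $\A(1,b+1)$, this difference equals $(\nabla_zv,\ v\nabla_z^2u_0+u_0\nabla_z^2v)$. Indeed, the entries with a $y$-derivative lie in $\A(1,b+1)$, and the other omitted terms lie in $\A(2,b)$. Expanding $\Pi$ about $J_0$ and using (\ref{eq:jet}), we find that
\begin{align}
\M(u+v)-\M(u)&\in\A(1,b),\label{eq:diff}\\
\M(u+v)-\M(u)-L_yv&\in\A(1,b+1).\label{eq:lin}
\end{align}
Here $L_y$ is the linearization at $u_0(\cdot,y)$ of the operator $\M$ in the variable $z$ alone. By scaling, $L_y\big(\rho V(\cdot/\rho)\big)=(LV)(\cdot/\rho)$.

If $f\in\A(1,b)$ is radial in $z$ and $b\ge0$, then $L_yv=f$ has the radial solution
\[
v(z,y)=\rho\,\big(G\tilde f(\cdot,y)\big)(z/\rho).
\]
The operator $G$ is linear, continuous and independent of $y$, so it commutes with $\partial_y$. For $|\xi|\le R/\rho$, the estimates (\ref{eq:rescaled}) and (\ref{eq:G0}) give
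\[
|\partial_y^\beta G\tilde f|\le C\rho^{1+b-\delta}\langle\xi\rangle^{b+1}\log(2+|\xi|).
\]
The logarithm is $O(\rho^{-\delta})$ in this range. Estimate (\ref{eq:G1}) gives the corresponding bounds for the $\xi$-derivatives. Hence $v\in\A(1,b+1)$.

We can therefore define $v_b\in\A(1,b)$ and $u_b$, for $b=1,2,\dots$, by
\[
L_yv_b=-\M(u_{b-1}),\qquad u_b=u_{b-1}+v_b.
\]
At each step, (\ref{eq:lin}) shows that $\M(u_b)\in\A(1,b)$.

Next we merge these approximate solutions, using more terms as $y$ approaches $K$, as in the proof of Borel's lemma. Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions $\chi(\rho/t)$ satisfy the estimates for $\A(0,0)$ uniformly in $t>0$, and $\rho\le2t$ on their supports. Using the estimates for $v_b$ with $\delta=1/(2b)$, we can thus choose $t_b\to0$, independent of $\epsilon$, so that
\[
\big|\partial_z^\gamma\partial_y^\beta\big(\chi(\rho/t_b)v_b\big)\big|\le b^{-b}\rho^{1-1/b}\sigma^{b-|\gamma|}
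\quad\text{for }|\gamma|+|\beta|\le b,\ |z|\le b.
\]
The sum
\[
\bar u=u_0+\sum_{i\ge1}\chi(\rho/t_i)v_i
\]
is locally finite on $\R^4\times\Omega$. By the choice of the $t_i$, the sum of the terms with $i>b$ lies in $\A(1,b+1)$. Each function $(\chi(\rho/t_i)-1)v_i$ lies in that space too, because $\sigma\ge t_i$ on its support. Hence $\bar u-u_b\in\A(1,b+1)$ for every $b\ge0$.

Finally we merge $\bar u$ with the cone by setting
\[
u=\chi(|z|)\,\bar u+(1-\chi(|z|))\,|z|.
\]
The difference $u-\bar u$ is supported in $\{|z|\ge1\}$. By Lemma \ref{lem:leaf}(3), it lies in $\A(1,b)$ for every $b$. Thus $u-u_b\in\A(1,b+1)$ for every $b\ge0$, and (\ref{eq:diff}) gives $\M(u)\in\A(1,b)$. This proves Claim \ref{claim:formal}.

\medskip
We turn to Claim \ref{claim:closed}$(a)$. Choose $R>10$ with $K\cup\Omega_-\subset\{|y|<R-1\}$, and consider the bounded open set $E\cap\{|z|<R,\ |y|<R\}$. Note that $u(z,y)\le\max(|z|,5)$.

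This set is connected, because each of its points can be joined within it to the connected set $\{x=0,\ 5<|z|<R,\ |y|<R\}$. If $y\notin\Omega_-$, we move $x$ radially to $0$ and then move $z$ outward. If $y\in\Omega_-$, we make the same moves in the opposite order. The complement of its closure is connected as well: we can send $x$ radially to infinity, after first moving $z$ to $0$ if $y\in\Omega_-$ and $|z|\le R$.

The hypersurfaces $\Sigma$, $\{|z|=R\}$ and $\{|y|=R\}$ meet transversally and away from $K'$. Rounding the corners gives a bounded connected open set $E_0$ with connected exterior. Its boundary is smooth outside $K'$, and $E_0$ agrees with $E$ on $\{|z|<R-1,\ |y|<R-1\}$.

A primitive codimension one class in a closed connected oriented manifold is represented by a connected closed embedded oriented hypersurface \cite{MP}. Let $S$ represent $\alpha_0$ in this way. Then $M\setminus S$ is connected, since $\alpha_0\ne0$. After an isotopy, $S$ misses a closed coordinate ball that contains $\overline{E_0}$ in its interior, and then $M\setminus(S\cup\overline{E_0})$ is connected. Through this set, join a point of $\partial E_0$ with $|z|=R$ to the positive side of $S$ by an embedded arc. Let $\Sigma_M$ be the connected sum of $\partial E_0$ and $S$ along a thin tube about the arc. It is homologous to $S$. The tube does not disconnect $M\setminus(S\cup\overline{E_0})$, and its interior joins $E_0$ to the negative side of $S$. This proves $(a)$.

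For $(b)$, we merge the foliation near $K'$ with a foliation by parallel hypersurfaces along the rest of $\Sigma_M$, and again adjust the metric afterwards. Choose a metric on $M$ equal to $e^{2\omega/(n-1)}g_0$ near $K'$. Using a cutoff function, interpolate between $F$ and the signed distance to $\Sigma_M$. We obtain a function on a neighborhood of $\Sigma_M$, still called $F$, whose zero set is $\Sigma_M$ and which is smooth without critical points near $\Sigma_M\setminus K'$. On some open neighborhood $V$ of $K'$, both $F$ and the metric are those of part (1).

Choose open sets $K'\subset V_2\Subset V_1\Subset V$. Since $H_F=0$ on $(\Sigma_M\cap V)\setminus K'$, there is a function $a\in C^\infty(M)$ that vanishes on $V_1$ and equals $-H_F/|\nabla F|$ on $\Sigma_M\setminus K'$. With $X=\nabla F/|\nabla F|$, we then have
\[
H_F+X\cdot\nabla(aF)=hF
\]
near $\Sigma_M\setminus K'$, where $h$ is smooth, and $h>0$ in $V_1$. Let $b\ge0$ be a smooth function that vanishes on $V_2$ and is so large on the compact set $\Sigma_M\setminus V_1$ that $h+2b|\nabla F|>0$ there. Choose $\varphi\in C^\infty(M)$ equal to $aF+bF^2$ near $\Sigma_M$ and to zero on $V_2$. Near $\Sigma_M\setminus K'$,
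\[
H_F+X\cdot\nabla\varphi=\big(h+2b|\nabla F|+F\,X\cdot\nabla b\big)F.
\]
The factor in parentheses is positive on $\Sigma_M\setminus K'$, and hence on a neighborhood $N'$ of that set. Multiply the metric by $e^{2\varphi/(n-1)}$ to obtain $\hat g$. By (\ref{eq:conformal}), $F$ is a barrier for $\hat g$ on $N=N'\cup V_2$. This proves Claim \ref{claim:closed}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows because $\R^{n-8}$ contains compact sets of every dimension in $[0,n-8]$, and Cantor sets of positive measure.

For (2), take $K=\{0\}\cup\{1/i:i\ge1\}$. Let $y_i$ be the midpoint of $I_i=(\frac1{i+1},\frac1i)$, and let $\Omega_-$ be the union of the $I_i$ with $i$ even. Let $g$ and $\Sigma_M$ be as constructed above. Fix a unit vector $e_1\in\R^4$, and let $D_r\subset\R^4$ be the closed ball of radius $r$. Define piecewise smooth $4$-spheres in the regular part of $\Sigma_M$ by
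\[
\Lambda_i=\begin{cases}
\{(u(z,y)e_1,z,y):(z,y)\in\partial(D_4\times[y_{i+2},y_i])\},&\text{if $i$ is odd};\\
\{(x,u(x,y)e_1,y):(x,y)\in\partial(D_3\times[y_{i+2},y_i])\},&\text{if $i$ is even}.
\end{cases}
\]
The spheres $\Lambda_{4j+1}$ and $\Lambda_{4k+2}$ are disjoint if $j\ne k$. If $j=k$, they meet only at $(3e_1,3e_1,y_{4j+3})$. At that point the first is tangent to the radial direction and to the $z$-sphere, while the second is tangent to the $x$-sphere and to the $y$-axis. So the intersection is transverse in $\Sigma_M$. It follows that a closed oriented $8$-manifold containing a copy of a neighborhood of $m$ of these pairs has fourth Betti number at least $m$.

O. Chodosh, C. Mantoulidis and F. Schulze \cite{CMS} proved that, given a nonzero class in $H_8$ of a closed oriented $9$-manifold, every metric is a $C^\infty$ limit of metrics for which the class contains a minimizer without singular points. Choose such metrics $g_i\to g$, with minimizers $T_i$ in $\alpha$. By compactness and the uniqueness in Theorem \ref{thm:main}(2), the $T_i$ converge to $[\![\Sigma_M]\!]$, and their masses converge to its mass. The limit has multiplicity one. By Allard's theorem, the convergence is smooth and graphical near each compact subset of the regular part. Hence, for every $m$, the support of $T_i$ has fourth Betti number at least $m$ once $i$ is large.
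\end{proof}

\end{document}
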